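\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\lev}{\mathrm{Lev}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\Coll}{\mathrm{Coll}}
\newcommand{\force}{\Vdash}
\newcommand{\restr}{\upharpoonright}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cB}{\mathcal{B}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coroll}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\begin{document}
\title{Strong Tree Properties up to the First Fixed Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

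\begin{abstract}
From a proper class of supercompact cardinals we force the super tree property (ITP) at every regular cardinal in $[\aleph_2,\nu^+]$, where $\nu$ is the first fixed point of the aleph function. In this model $\nu$ is a strong limit. The construction also works for smaller $\nu$ of countable cofinality, such as $\aleph_\omega$, and there it is optimal: we prove in ZFC that if a singular strong limit $\nu$ is not a fixed point, then the strong tree property fails at some regular cardinal in $[\aleph_2,\nu^{++}]$.
\end{abstract}

\maketitle

\noindent{\bf Key Words:} tree property, supercompact cardinals, singular cardinals, forcing.

\noindent{\bf Mathematical Subject Classification:} 03E55, 03E35, 03E05.

\section{Introduction}

The strong and the super tree properties are two-cardinal versions of the tree property. By theorems of Jech \cite{Jech} and Magidor \cite{Magidor}, they single out, respectively, the strongly compact and the supercompact cardinals among the inaccessibles. Weiss \cite{Weiss} showed that small cardinals can have them too, and Fontanella \cite{F1} forced the super tree property at $\aleph_2$ and $\aleph_3$ together. We study how far this interval can be extended. The question whether it can contain every regular cardinal above $\aleph_1$ is asked, for instance, in \cite{HS}.

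Fontanella \cite{F2} and Unger \cite{U3} obtained the super tree property at all $\aleph_n$, $n\geq2$, in the model of Cummings and Foreman \cite{CF}. Hachtman and Sinapova \cite{HS} obtained it at $\aleph_{\omega+1}$. Adkisson \cite{A1} combined these results, at the price of either omitting $\aleph_2$ and $\aleph_3$ or having only the strong tree property at $\aleph_{\omega+1}$. Extending work of Golshani and Hayut \cite{GH}, he also forced the super tree property on any countable initial segment of the successors of singular cardinals \cite{A2}. For the ordinary tree property, Neeman \cite{Neeman} reached $\aleph_{\omega+1}$. The longest interval known to us is $[\aleph_2,\aleph_{\omega^2+3}]$, obtained with $\aleph_{\omega^2}$ strong limit by Cummings, Hayut, Magidor, Neeman, Sinapova and Unger \cite{six}.

We prove that \emph{the super tree property can hold at every regular cardinal from $\aleph_2$ to the successor of the first $\nu$ with $\aleph_\nu=\nu$} (Theorem \ref{main}). This interval contains successors and double successors of singular cardinals of every cofinality below $\nu$, and the result is new even for the ordinary tree property. The same theorem gives the interval $[\aleph_2,\aleph_{\omega+1}]$, with $\aleph_\omega$ strong limit, from $\omega$ supercompact cardinals.

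We also find an obstruction in ZFC: \emph{the strong tree property cannot hold at all regular cardinals in $[\aleph_2,\nu^{++}]$ if $\nu$ is a singular strong limit and $\nu<\aleph_\nu$} (Corollary \ref{obstruction}). In particular, the theorem of \cite{six}, whose interval overlaps a strong limit, has no analogue for the strong tree property. The proof settles a special case of the question whether the strong tree property implies the Singular Cardinal Hypothesis (see \cite{A3}).

Our forcing descends from those of Mitchell \cite{Mitchell}, Abraham \cite{Abraham} and Cummings--Foreman \cite{CF}. There are two new ingredients. The first lets one Cohen forcing serve a whole interval of supercompact cardinals: it adds subsets of a cardinal $\theta^+$ which is then collapsed to $\theta$. The second is a proof of the super tree property at the successor of a singular cardinal from generic embeddings added by closed forcing. It keeps the two-embedding plan of Magidor and Shelah \cite{MS} and the treatment of stationarity in \cite{HS}. Unlike \cite{Neeman,HS}, it needs no special choice of the cardinal that becomes $\aleph_1$, so it applies to all the singular cardinals of the interval at once.

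Definitions are recalled in \S\ref{prelim} and \S\ref{defs}. In \S\ref{pres} we collect preservation results, and in \S\ref{sing} we treat successors of singular cardinals. The forcing is defined in \S\ref{forcing} and analysed in \S\ref{factoring}. The main theorem is proved in \S\ref{maintheorem}, and the obstruction in \S\ref{zfc}.

\section{Preliminaries and Notation}\label{prelim}

Forcing notions are nonempty preorders, stronger conditions are smaller, and $p\equiv q$ means $p\leq q\leq p$. A forcing is \emph{$\kappa$-closed} (\emph{$\kappa$-directed closed}) if decreasing sequences of length $<\kappa$ (directed sets of size $<\kappa$) have lower bounds. When we compare the sequences in two models, we mean sequences of ordinals.

An order preserving map $\pi:\bQ\to\bP$ is a \emph{projection} if it preserves the top element and, whenever $p\leq\pi(q)$, some $q'\leq q$ has $\pi(q')\leq p$. If $G$ is $\bP$-generic, forcing over $V[G]$ with the quotient $\pi^{-1}[G]$ gives a $\bQ$-generic filter whose image generates $G$.

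\begin{lemma}[Easton; see \cite{CF}]
Let $\kappa$ be regular, $\bA$ be $\kappa$-c.c., $\bU$ be $\kappa$-closed, and $A\times U$ be generic. Then $\bA$ is $\kappa$-c.c.\ in $V[U]$, and all ${<}\kappa$-sequences of $V[A\times U]$ lie in $V[A]$. Hence $\kappa$ stays regular, and every set of ordinals of size $<\kappa$ is covered by such a set from $V$.
\end{lemma}

\begin{lemma}[Laver \cite{Laver}]
For supercompact $\kappa$ there is $\ell_\kappa:\kappa\to V_\kappa$ with the following property. For every $x$ and $\chi$, some elementary $j:V\to N$ with critical point $\kappa$ satisfies $j(\kappa)>\chi$, ${}^\chi N\subseteq N$ and $j(\ell_\kappa)(\kappa)=x$.
\end{lemma}

We use Silver's criterion: if $G$ and $H$ are generic for $\bP$ and $j(\bP)$, and $j[G]\subseteq H$, then $j:V\to N$ lifts to $j:V[G]\to N[H]$.

A forcing \emph{adds a $(\kappa,\chi)$-embedding} if in its extensions there is an elementary $j:V\to M$, with $M$ transitive and critical point $\kappa$, such that $j(\kappa)>\chi$ and $j[\chi]\in M$. In that case, for every $Y\in V$ of size at most $\chi$, the set $j[Y]$ belongs to $M$ and has size $<j(\kappa)$ there.

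\section{The Strong and the Super Tree Properties}\label{defs}

We use the formulation of \cite{F1}. Let $\kappa\geq\aleph_2$ be regular and $\lambda\geq\kappa$.

\begin{definition}
A \emph{$(\kappa,\lambda)$-tree} is a set $F$ of functions $f:X\to2$, with $X\in[\lambda]^{<\kappa}$, which is closed under restrictions and whose levels $\lev_X=\{f\in F:\dom(f)=X\}$ are all nonempty and of size $<\kappa$. A \emph{cofinal branch} is a function $b:\lambda\to2$ with $b\restr X\in\lev_X$ for all $X$. A \emph{level sequence} $D$ chooses some $D(X)\in\lev_X$ for each $X$. A cofinal branch $b$ is \emph{ineffable} for $D$ if $b\restr X=D(X)$ for stationarily many $X$.
\end{definition}

\begin{definition}
The cardinal $\kappa$ has the \emph{strong tree property} if, for all $\lambda\geq\kappa$, every $(\kappa,\lambda)$-tree has a cofinal branch. It has the \emph{super tree property} if every level sequence of every such tree has an ineffable branch.
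\end{definition}

The super tree property implies the strong one, which implies that there are no $\kappa$-Aronszajn trees. When we speak of a cofinal branch in an outer model, $X$ still ranges over the $[\lambda]^{<\kappa}$ of the original model.

\section{The Preservation Theorems}\label{pres}

The first two lemmas are versions of results of Unger \cite{U2,U1}. We include proofs of the forms we need.

\begin{lemma}\label{square}
Let $\kappa$ be regular and $\bA\times\bA$ be $\kappa$-c.c. Suppose that $b:\lambda\to2$ is in $V[A]$, and that $b\restr X\in V$ for all $X\in([\lambda]^{<\kappa})^V$. Then $b\in V$.
\end{lemma}

\begin{proof}
Work below a condition forcing that $\dot b$ is a counterexample. For $i<\kappa$, choose a condition deciding $\dot b\restr\{\zeta_{i'}:i'<i\}$. Then choose $\zeta_i$ and two extensions $a_i^0,a_i^1$ of that condition with $a_i^k\force\dot b(\zeta_i)=k$. The pairs $(a_i^0,a_i^1)$ form an antichain.
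\end{proof}

\begin{lemma}\label{formerly}
Let $\sigma<\kappa$ be regular, with $2^\eta\geq\kappa$ for some $\eta<\sigma$. Let $\bA$ be $\sigma$-c.c., $\bU$ be $\sigma$-closed, and $b:\lambda\to2$ be in $V[A\times U]$. Suppose that $V[A]$ contains a cofinal $I\subseteq[\lambda]^{<\kappa}$ and a family $\langle L_X:X\in I\rangle$ of sets of size $<\kappa$, with $b\restr X\in L_X$ for all $X\in I$. Then $b\in V[A]$.
\end{lemma}

\begin{proof}
Work below a condition forcing that $\dot b$ is a counterexample. Any $(a,u^0,u^1)\in\bA\times\bU\times\bU$ can be extended so that $(a,u^0)$ and $(a,u^1)$ decide some $\dot b(\zeta)$ differently. To see this, first extend $a$ and find two extensions of $u^0$ that disagree about some $\dot b(\zeta)$; then extend $(a,u^1)$ to decide it.

Repeat this along an antichain of $\bA$, decreasing $u^0$ and $u^1$, until the antichain is maximal. This takes fewer than $\sigma$ steps. So each $u$ has extensions $u^0,u^1$ which are forced by $\bA$ to disagree about $\dot b$ somewhere on a fixed set of size $<\sigma$.

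Take $\eta$ least with $2^\eta\geq\kappa$, and iterate this splitting along ${}^{<\eta}2$, taking lower bounds at limits. We get conditions $u_x$, for $x\in{}^\eta2$, which in $V[A]$ disagree pairwise on one set $Y$ of size $<\kappa$. In $V[A]$, take $X\in I$ containing $Y$ and extend each $u_x$ to decide $\dot b\restr X$. This gives $|L_X|\geq\kappa$, a contradiction.
\end{proof}

Until the end of \S\ref{sing}, $\nu$ is singular, $\tau=\cf(\nu)$ and $\nu^{<\tau}=\nu$. We fix $\lambda>\nu$ and put $\cX=[\lambda]^{\leq\nu}$. The next lemma is a Baire category argument, akin to the proof that $\sigma$-closed forcing cannot specialize a tree (compare \cite{Tod}).

\begin{lemma}\label{baire}
Let $\bR$ be $\tau^+$-closed, let $p_0\in\bR$, and let $\dot k_X$ be a name for an ordinal below $\tau$, for each $X\in\cX$. Then there are $p\leq p_0$ and $k<\tau$ such that, for every set $Q$ of at most $\nu$ extensions of $p$, the set
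$$I(Q)=\{X\in\cX:\text{ every $q\in Q$ has an extension forcing }\dot k_X\leq k\}$$
is cofinal in $\cX$.
\end{lemma}

\begin{proof}
Suppose not. For all $p\leq p_0$ and $k<\tau$, choose a set $Q(p,k)$ of at most $\nu$ extensions of $p$, and $X(p,k)\in\cX$, such that for each $X\supseteq X(p,k)$ some member of $Q(p,k)$ forces $\dot k_X>k$.

As $\nu^{<\tau}=\nu$, there is a set $R\ni p_0$ of at most $\nu$ extensions of $p_0$ which includes $Q(p,k)$ for all $p\in R$ and $k<\tau$, and which contains a lower bound for each of its decreasing sequences of length $<\tau$. Put $X=\bigcup\{X(p,k):p\in R,\ k<\tau\}\in\cX$. Inside $R$ we can build a decreasing sequence $\langle p_k:k<\tau\rangle$ with $p_{k+1}\force\dot k_X>k$. A lower bound in $\bR$ forces $\dot k_X\geq\tau$, which is absurd.
\end{proof}

Fix an increasing sequence $\langle\nu_k:k<\tau\rangle$ of infinite cardinals cofinal in $\nu$. Given a $(\nu^+,\lambda)$-tree, we enumerate $\lev_X=\{f^X_\zeta:\zeta<\nu\}$ and put $S^k_X=\{f^X_\zeta:\zeta<\nu_k\}$. The following is a form of the branch lemma of Magidor and Shelah \cite{MS}.

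\begin{lemma}\label{ms}
A $\tau^+$-closed forcing adds no cofinal branch to a $(\nu^+,\lambda)$-tree.
\end{lemma}

\begin{proof}
Suppose that $p_0$ forces $\dot b$ to be a new branch. Let $\dot k_X$ name the least $k$ with $\dot b\restr X\in S^k_X$, and take $p,k$ from Lemma \ref{baire}. Let $P_X$ be the set of values of $\dot b\restr X$ forced by extensions of $p$.

Since $\dot b$ is new and $|P_X|\leq\nu$, there is an increasing sequence $\langle X_i:i\leq\nu_k^+\rangle$ in $\cX$ such that every member of $P_{X_i}$ has two extensions in $P_{X_{i+1}}$. Let $X$ be its last term and fix $f\in P_X$. For each $i<\nu_k^+$, some member of $P_X$ agrees with $f$ on $X_i$ but not on $X_{i+1}$. So there is a set $Q$ of $\nu_k^+$ extensions of $p$ forcing distinct values of $\dot b\restr X$. If $Y\in I(Q)$ contains $X$, all these values are restrictions of members of $S^k_Y$. This contradicts $|S^k_Y|\leq\nu_k$.
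\end{proof}

\section{Successors of Singular Cardinals}\label{sing}

\begin{theorem}\label{singular}
Let $\nu$ be singular of cofinality $\tau$, with $\nu^{<\tau}=\nu$. Suppose that for every $\rho<\nu$ and every $\chi$ there are $\kappa\in(\rho,\nu)$ and a $\tau^+$-closed forcing which
\begin{enumerate}
\item adds a $(\kappa,\chi)$-embedding, and
\item forces that the range of every $\rho$-sequence is covered by a set of the ground model of size at most $\nu$.
\end{enumerate}
Then $\nu^+$ has the super tree property.
\end{theorem}

\begin{proof}
Suppose that $D$ is a level sequence of a $(\nu^+,\lambda)$-tree $F$ with no ineffable branch. Apply the hypothesis with $\rho=\tau$ and $\chi=|\cX|$ to get a forcing $\bR$ adding $j:V\to M$. In the extension put $z=\bigcup j[\cX]$. If $C\subseteq\cX$ is a club of $V$, then $j[C]\in M$ is a directed subset of $j(C)$ of size $<j(\nu)$ with union $z$. Hence $z\in j(C)$. Put $g=j(D)(z)$.

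The critical point of $j$ is above $\tau$, so for each $X\in\cX$ there is a least $k_X<\tau$ with
$$g\restr j(X)\in j(S_X^{k_X}).$$
Back in $V$, apply Lemma \ref{baire} to the names $\dot k_X$, obtaining $p$, $k$ and the function $I$.

\begin{claim}\label{few}
There are a set $\cB$ of at most $\nu$ cofinal branches of $F$, and $X^*\in\cX$, with the following property. For all $X\supseteq X^*$ and $q\leq p$ there is $Y\in I(\{q\})$, $Y\supseteq X$, such that every $f\in S^k_Y$ with $f\restr X\in S^k_X$ agrees on $X$ with a member of $\cB$.
\end{claim}

\begin{proof}
Apply the hypothesis again, with $\rho=\nu_k$ and $\chi=|\cX|+|\bR|$, and force over $V$ to get $i:V\to M'$. By elementarity, $i(I)(\{i(q):q\leq p\})$ is cofinal in $i(\cX)$. Choose a member $Y^*$ of it which contains $\bigcup i[\cX]$. Since $i(\nu_k)=\nu_k$, we can write $i(S^k)_{Y^*}=\{h_\zeta:\zeta<\nu_k\}$. Define $b_\zeta:\lambda\to2$ by $b_\zeta(\alpha)=h_\zeta(i(\alpha))$.

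If $b_\zeta$ is a cofinal branch of $F$, it lies in $V$ by Lemma \ref{ms}. Otherwise choose $X_\zeta\in\cX$ with $b_\zeta\restr X_\zeta\notin F$. By (2), $V$ contains a set $\cB$ of at most $\nu$ branches which includes every $b_\zeta$ of the first kind, and some $X^*\in\cX$ contains every $X_\zeta$.

Let $X\supseteq X^*$ and $q\leq p$. Suppose that $h_\zeta\restr i(X)\in i(S^k_X)=i[S^k_X]$, say $h_\zeta\restr i(X)=i(f)$. Then $b_\zeta\restr X=f\in F$. So $b_\zeta\in\cB$, and $h_\zeta$ agrees with $i(b_\zeta)$ on $i(X)$. Thus $Y^*$ witnesses the image under $i$ of the required statement about $X$ and $q$. By elementarity that statement holds in $V$.
\end{proof}

Enlarge $X^*$ so that distinct members of $\cB$ differ on it. No member of $\cB$ is ineffable and $|\cB|\leq\nu$, so for club many $X$ we have $D(X)\neq b\restr X$ for all $b\in\cB$. Hence $\bR$ forces that $g\neq b\restr z$ for all $b\in j(\cB)$. At most one $b\in j(\cB)$ agrees with $g$ on $j(X^*)$, and it differs from $g$ at a point of $z=\bigcup j[\cX]$. So there are $q_0\leq p$ and $X_0\supseteq X^*$ such that
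$$q_0\force\text{no member of $j(\cB)$ agrees with $g$ on $j(X_0)$}.$$

Choose $X\in I(\{q_0\})$ containing $X_0$, and $q\leq q_0$ forcing $\dot k_X\leq k$. Take $Y$ from Claim \ref{few}, and force below an extension of $q$ which forces $\dot k_Y\leq k$. Then $g\restr j(Y)\in j(S^k_Y)$ and $g\restr j(X)\in j(S^k_X)$. By the choice of $Y$ and elementarity, $g$ agrees on $j(X)$ with a member of $j(\cB)$. This contradicts the choice of $q_0$.
\end{proof}

\section{The Main Forcing}\label{forcing}

Assume that there is a proper class of supercompact cardinals. Let $\kappa_0=\omega$. If $\xi$ is zero or a successor, let $\kappa_{\xi+1}$ be the least supercompact above $\kappa_\xi$. If $\xi$ is a limit, let $\kappa_\xi=\sup_{\eta<\xi}\kappa_\eta$ and $\kappa_{\xi+1}=\kappa_\xi^+$. Let $\delta^*$ be least with $\kappa_{\delta^*}=\delta^*$. Then $\cf(\delta^*)=\omega$, and $\kappa_\xi$ is singular for every limit $\xi\leq\delta^*$.

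Fix $\delta\leq\delta^*$ of cofinality $\omega$, and put $\Theta=\kappa_\delta$. Let $K$ be the set of $\kappa_{\xi+1}$ with $\xi<\delta$ zero or a successor. These are the only supercompact cardinals we use. For $\kappa=\kappa_{\xi+1}\in K$ we write $\kappa^-=\kappa_\xi$, and we call $[\kappa^-,\kappa)$ a \emph{block}.

\begin{lemma}\label{theta}
There is an increasing sequence $\theta_n=\kappa_{\epsilon_n}$, $n<\omega$, cofinal in $\Theta$, such that $\epsilon_n=n$ for $n\leq3$, $\theta_n\in K$ for $n\geq1$, and $\epsilon_{n+3}<\theta_n$ for all $n$.
\end{lemma}

\begin{proof}
Take $\langle\delta_n:n<\omega\rangle$ increasing and cofinal in $\delta$. For $n\geq1$ put
$$\epsilon_{n+3}=\max(\epsilon_{n+2},\min(\delta_n,\theta_n^-))+2.$$
Only cofinality needs checking. If $\epsilon=\sup_n\epsilon_n<\delta$, then $\theta_n^-<\epsilon$ for all large $n$. So $\kappa_\epsilon=\epsilon$, contrary to $\delta\leq\delta^*$.
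\end{proof}

For $\beta<\Theta$, put $\ell(\beta)=\ell_\kappa(\beta)$ if $\kappa^-<\beta<\kappa\in K$, and $\ell(\beta)=\emptyset$ otherwise.

\begin{definition}
There are two kinds of \emph{coordinates}. Each coordinate $\gamma$ has a \emph{memory} $m(\gamma)\leq\gamma$ and a \emph{degree} $c(\gamma)$.
\begin{enumerate}
\item The \emph{main} coordinates are $\omega$ and the inaccessibles $\gamma<\Theta$ with $\ell[\gamma]\subseteq V_\gamma$. If such a $\gamma$ lies in the block $[\kappa^-,\kappa)$, then $m(\gamma)=\gamma$ and $c(\gamma)=\kappa^-$.
\item The \emph{Cohen} coordinates are the successor ordinals in $(\theta_1,\Theta)$. If such a $\gamma$ lies in $(\theta_{k+1},\theta_{k+2})$, then $m(\gamma)=\theta_k$ and $c(\gamma)=\theta_k^+$.
\end{enumerate}
\end{definition}

Every member of $K$ is a main coordinate, and so is every memory. The main coordinates are stationary in each $\kappa\in K$.

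\begin{definition}\label{P}
We define $\bP_\alpha$ by recursion on $\alpha\leq\Theta$, and put $\bP=\bP_\Theta$. A condition of $\bP_\alpha$ is a function $p$ on a set of coordinates below $\alpha$ such that
\begin{enumerate}
\item $\dom(p)\cap\beta$ is bounded in $\beta$, for each main coordinate $\beta$;
\item for each $k$, $\dom(p)$ has at most $\theta_k$ Cohen coordinates of memory $\theta_k$;
\item $p(\gamma)$ is a $\bP_{m(\gamma)}$-name for an element of $\dot\bQ_\gamma$.
\end{enumerate}
We let $p\leq q$ if $\dom(p)\supseteq\dom(q)$ and $p\restr m(\gamma)\force p(\gamma)\leq q(\gamma)$ for all $\gamma\in\dom(q)$.

For Cohen $\gamma$, $\dot\bQ_\gamma$ is $\{0,1\}$ ordered by equality. For main $\gamma$, $\dot\bQ_\gamma$ is $\ell(\gamma)$ if this is a $\bP_\gamma$-name for a $c(\gamma)$-directed closed forcing. Otherwise it names the $\Coll(c(\gamma),(\gamma^+)^V)$ of the extension by $\bP_\gamma$.
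\end{definition}

The collapse is understood to be trivial if $c(\gamma)$ is not regular in that extension; we shall see that this never happens. We use one name of least rank from each class of names forced to be equal. By induction, if $\beta>\omega$ is a main coordinate, then $\bP_\alpha\in V_\beta$ for $\alpha<\beta$, and $\bP_\beta=\bigcup_{\alpha<\beta}\bP_\alpha$. Since $\ell(\theta_k)=\emptyset$, the forcing at coordinate $\theta_k$ is $\Coll(\theta_k,\theta_k^+)$.

We often use the following consequence of the definition of the order: if $p,q$ are conditions and $p\cup q$ is a function, then $p\cup q$ is their greatest lower bound.

\section{Factoring the Main Forcing}\label{factoring}

Let $G$ be $\bP$-generic and $G_\alpha=G\cap\bP_\alpha$. For $Z\in V$, let $\bP(Z)$ be the set of conditions with domain included in $Z$. In $V[G_\alpha]$, order $\bP^\alpha=\bP([\alpha,\Theta))$ by
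$$r'\leq_\alpha r\iff p\cup r'\leq r\text{ for some }p\in G_\alpha.$$
As for ordinary iterations, $\bP$ is equivalent to $\bP_\alpha*\dot\bP^\alpha$, and the second generic is $G\cap\bP^\alpha$.

\begin{lemma}\label{bounds}
Let $\chi$ be a cardinal of $V$, and let $Z\in V$ be a set of coordinates with $m(\gamma)\geq\alpha$ and $c(\gamma)>\chi$ for all $\gamma\in Z$. In $V[G_\alpha]$, let $E=\{d_i:i<\chi\}\subseteq\bP(Z)$ be $\leq_\alpha$-directed.
\begin{enumerate}
\item $E$ has a $\leq_\alpha$-lower bound $t\in\bP(Z)$.
\item If $r\in\bP^\alpha$ is a lower bound of $E$ and $e=r\restr(\Theta\setminus Z)$, then $t$ can be chosen with $e\cup t\equiv_\alpha r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix names $\dot d_i$, and $p\in G_\alpha$ forcing the hypotheses. In $V$, let $Y$ be the union of the domains of all values that extensions of $p$ force for some $\dot d_i$. It is a union of at most $\chi\cdot|\bP_\alpha|$ domains, and $\chi\cdot|\bP_\alpha|\leq m(\gamma)$ for all $\gamma\in Z$. So $Y$ satisfies clauses (1) and (2) of Definition \ref{P}. In case (2) we have $Y\subseteq\dom(r)$, and we replace $Y$ by $\dom(r)\cap Z$.

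For $\gamma\in Y$, the extension by $\bP_{m(\gamma)}$ contains the set $E_\gamma$ of interpretations of those $d_i(\gamma)$ that are defined. Let $t(\gamma)$ name a lower bound of $E_\gamma$ if there is one, and any element of $\bQ_\gamma$ otherwise. In case (2), choose $r(\gamma)$ whenever it is a lower bound.

We show by induction on $\beta$ that $p'\cup t\restr\beta\leq d\restr\beta$ whenever $p'\leq p$ forces $\dot d_i=d$. Consider $\gamma\in Y$, and a $\bP_{m(\gamma)}$-generic filter containing $p\cup t\restr m(\gamma)$. By the inductive hypothesis it contains every $d_i\restr m(\gamma)$, so $E_\gamma$ is directed. Then $E_\gamma$ has a lower bound: if $\gamma$ is main this follows from $\chi<c(\gamma)$, and if $\gamma$ is Cohen then $E_\gamma$ has at most one element. So $t(\gamma)$ is interpreted as a lower bound, and (1) follows.

In case (2), $p\cup r\restr m(\gamma)$ forces $t(\gamma)=r(\gamma)$ for each $\gamma\in Y$. By induction on $\beta$, the restrictions to $\beta$ of $p\cup r$ and $p\cup e\cup t$ are equivalent.
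\end{proof}

Consider the following suborders of $\bP^\alpha$:
$$\bA^\alpha=\bP(\{\gamma\geq\alpha:m(\gamma)<\alpha\}),\qquad\bT^\alpha=\bP(\{\gamma:m(\gamma)\geq\alpha\}).$$
Part (1) of the lemma, and part (2) for singletons, give the next corollary.

\begin{coroll}\label{projection}
Let $\alpha$ lie in the block $[\kappa^-,\kappa)$. In $V[G_\alpha]$, the forcing $\bT^\alpha$ is $\kappa^-$-directed closed, and $(a,t)\mapsto a\cup t$ is a projection from $\bA^\alpha\times\bT^\alpha$ to $\bP^\alpha$. The same holds if all three posets are intersected with some $\bP_\beta$. In particular, $\bT^\kappa$ is $\kappa$-directed closed for $\kappa\in K$.
\end{coroll}

For a set of ordinals $X\in V$, let $\bC_k(X)$ consist of the functions in $V$ which map a subset of $X$ of size at most $\theta_k$ to $\bP_{\theta_k}$-names for elements of $\{0,1\}$. Order it in $V[G_{\theta_k}]$ by reverse inclusion of the interpretations. As $|\bP_{\theta_k}|\leq\theta_k$, the interpretations are dense among the partial functions $X\to2$ of size at most $\theta_k$. So $\bC_k(X)$ is $\theta_k^+$-closed in $V[G_{\theta_k}]$.

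A \emph{Cohen product below $\kappa$} is a finite product of posets $\bC_k(X)$ with $\theta_k<\kappa$. If $\theta_n<\alpha\leq\theta_{n+1}$, then $\bA^\alpha$ has the form $\bC_{n-1}(X)\times\bC_n(X')$, with no first factor if $n=0$. Its coordinates lie below $\theta_{n+2}$.

\begin{lemma}\label{cc}
Let $\kappa\in K$ and $\kappa\leq\alpha\leq\Theta$. Let $\bU$ be $\kappa$-closed in $V[G_\kappa]$, and let $U$ be $\bU$-generic over $V[G_\alpha]$. Then in $V[G_\alpha][U]$ the cardinal $\kappa$ is regular, all Cohen products below $\kappa$ are $\kappa$-c.c., and all ${<}\kappa$-sequences lie in $V[G_\kappa][G_\alpha\cap\bA^\kappa]$. The last model is a $\kappa$-c.c.\ extension of $V$.
\end{lemma}

\begin{proof}
First, $\bP_\kappa*\bC$ is $\kappa$-c.c.\ for every Cohen product $\bC$ below $\kappa$. Indeed, let $(p_i,a_i)$ be conditions, for $i<\kappa$. By Fodor's lemma, $p_i\restr i$ is constant on a stationary set of main coordinates. So for $\kappa$ many $i$ the $p_i$ pairwise agree on their common domains. By the $\Delta$-system lemma and the inaccessibility of $\kappa$, two of the corresponding $a_i$ agree on their common domain too.

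By Corollary \ref{projection}, $V[G_\alpha][U]$ is included in a model $V[G_\kappa][A\times T\times U]$, where $A=G_\alpha\cap\bA^\kappa$ and $T\times U$ is generic for a $\kappa$-closed forcing. Easton's lemma, applied to $(\bA^\kappa\cap\bP_\alpha)\times\bC$ and to its first factor, gives the conclusions in that model. They pass to $V[G_\alpha][U]$.
\end{proof}

In particular, for $k\geq1$,
\begin{equation}\label{short}
\text{all ${<}\theta_k$-sequences of $V[G]$ lie in $V[G_{\theta_{k+1}}]$.}
\end{equation}

For the rest of this section, fix $n\geq1$ and $\kappa\in K$ with $\theta_n<\kappa\leq\theta_{n+1}$. Put
$$\theta=\theta_{n-1},\quad V'=V[G_\theta],\quad W=V[G_\kappa],\quad A=G\cap\bA^\kappa,\quad\bS=G\cap\bT^\kappa,$$
with $\bS$ ordered by $\leq_\kappa$. The quotient of $\bA^\kappa\times\bT^\kappa$ by $G$ is $A\times\bS$, and $A$ is directed. So forcing with $\bS$ over $V[G]$ gives a filter $T$ such that $A\times T$ is generic over $W$, and $G_\kappa$, $A$ and $T$ together generate $G$. In particular $V[G][T]=W[T][A]$.

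\begin{lemma}\label{Sclosed}
If $n\geq3$, then $\bS$ is $\theta_{n-2}$-closed in $V[G]$.
\end{lemma}

\begin{proof}
Let $E$ be a decreasing sequence in $\bS$ of length $<\theta_{n-2}$. By \eqref{short}, $E\in W$, and $\bA^\kappa\times\bT^\kappa$ is $\theta_{n-2}$-closed in $W$. For each $d\in E$, the pairs $(a,t)$ such that $a\cup t$ extends $d$ or is incompatible with it form a dense open set. The intersection of these sets is dense, so some $a\cup t\in G$ is a lower bound of $E$. Lemma \ref{bounds}(2) now gives a lower bound in $G\cap\bT^\kappa$.
\end{proof}

Let $\Sigma$ be the tree ${}^{<\theta}2$ of $V'$. It has size $\theta$ there, since either $\theta=\omega$, or $\theta$ is inaccessible in $V$ and $\bP_\theta$ is $\theta$-c.c.\ of size $\theta$.

\begin{lemma}\label{many}
In $W$, the tree $\Sigma$ has at least $\kappa$ branches of length $\theta$.
\end{lemma}

\begin{proof}
Coordinate $\theta$ adds a surjection $h:\theta\to(\theta^+)^V$ whose proper initial segments lie in $V'$. In $V$, choose $\kappa$ disjoint sets of Cohen coordinates in $(\theta_n,\kappa)$, each of order type $\theta^+$. The values of $G$ on these sets give distinct functions $g_i:(\theta^+)^V\to2$, for $i<\kappa$. These coordinates have memory $\theta$, so by density $g_i\restr y\in V'$ for every $y\in V'$ of size at most $\theta$ in $V'$. Hence the $g_i\circ h$ are distinct branches of $\Sigma$.
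\end{proof}

The closure of $\bS$ does not suffice for the usual splitting argument. Instead we build a splitting tree indexed by $\Sigma$ in $V'$, and follow it along the branches given by Lemma \ref{many}.

\begin{theorem}\label{Sbranch}
Forcing with $\bS$ over $V[G]$ adds no cofinal branch to a $(\kappa,\lambda)$-tree.
\end{theorem}

\begin{proof}
We work in $V'$ with $\bP^\theta$, writing $\leq$ and $\equiv$ for $\leq_\theta$ and $\equiv_\theta$. Let $\bT$ be the set $\bT^\kappa$ with this order. It is $\kappa$-closed by Lemma \ref{bounds}. The \emph{base} of $r\in\bP^\theta$ is its restriction to the coordinates of memory $<\kappa$. Let $\bB$ be the set of bases. The domain of a base meets $\kappa$ in a bounded set, and has at most $\theta_n$ other elements.

Suppose the theorem fails. Take $t^0\in\bT$ and $r^0\leq t^0$ such that $r^0$ forces: ``$\dot F$ is a $(\kappa,\lambda)$-tree, and $t^0$ forces in $\dot\bS$ that $\dot b$ is a new cofinal branch of $\dot F$''. Let $e^0$ be the base of $r^0$. By Lemma \ref{bounds}(2) we may strengthen $t^0$ so that $r^0\equiv e^0\cup t^0$.

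For $t\leq t^0$ in $\bT$, a \emph{fork below $t$} is a tuple $(r,t_0,t_1,\zeta)$ such that $t_0,t_1\leq t$ in $\bT$, $r\leq r^0,t_0,t_1$, and
$$r\force\text{``}t_i\force_{\dot\bS}\dot b(\zeta)=i\text{''}\qquad(i=0,1).$$
The base of the fork is the base of $r$.

\begin{claim}\label{forks}
There is a fork below every $t\leq t^0$.
\end{claim}

\begin{proof}
Let $G$ be generic containing $e^0\cup t$. Since $\dot b$ is new, there are $\zeta$ and $u_0,u_1\leq_\kappa t$ in $\bS$ with $u_i\force\dot b(\zeta)=i$. Choose $p\in G_\kappa\cap\bP^\theta$ with $p\cup u_i\leq t$ for both $i$. By Lemma \ref{bounds}(2), there are $t_i\leq t$ in $\bT$ with $p\cup t_i\equiv p\cup u_i$. Then $t_i\equiv_\kappa u_i$, so $t_i\in\bS$ also forces $\dot b(\zeta)=i$. Take $r\in G$ below $r^0,t_0,t_1$ forcing this.
\end{proof}

\begin{claim}\label{root}
There are $t^*\leq t^0$ and $e^*\in\bB$ such that, for all $t\leq t^*$ and $Y\in[\Theta]^{<\kappa}$, some fork below $t$ has a base $e'$ with $e'\restr Y\subseteq e^*$.
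\end{claim}

\begin{proof}
Suppose not. We build a decreasing sequence $\langle u_\eta:\eta<\kappa\rangle$ below $t^0$ in $\bT$, and an increasing continuous sequence $\langle Y_\eta:\eta<\kappa\rangle$ in $[\Theta]^{<\kappa}$, with $\eta\subseteq Y_\eta$ and $Y_{\eta+1}\in V$, such that
\begin{quote}
if $e\in\bB$ and $\dom(e)\subseteq Y_\eta$, then no fork below $u_{\eta+1}$ has a base $e'$ with $e'\restr Y_{\eta+1}\subseteq e$.
\end{quote}
This is possible because there are fewer than $\kappa$ such $e$. The failure of the claim lets us treat each of them in turn, and $\bT$ is $\kappa$-closed. We then enlarge $Y_{\eta+1}$ to a set in $V$.

Choose a main coordinate $\eta\in(\theta_n,\kappa)$ with $Y_\eta\cap\kappa=\eta$, and a fork below $u_\eta$, with base $e'$. The set $\dom(e')\cap\eta$ is bounded in $\eta$, and $|\dom(e')\setminus\kappa|\leq\theta_n$. As $\eta$ is regular in $V'$, there is a successor $\xi<\eta$ with $\dom(e')\cap Y_\eta\subseteq Y_\xi$. Then $e=e'\restr Y_\xi$ belongs to $\bB$, and $e'\restr Y_{\xi+1}=e$. This contradicts the choice of $u_{\xi+1}$.
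\end{proof}

Let $Z$ be the set of coordinates in $[\theta_n,\Theta)\setminus\dom(e^*)$. They have memory $\geq\theta$ and degree $>\theta$. So Lemma \ref{bounds} applies to directed subsets of $\bP(Z)$ of size at most $\theta$. Note that $\bT\subseteq\bP(Z)$.

Well-order $\Sigma$ so that shorter sequences come first. By recursion along this order we choose forks $(r_s,t_{s0},t_{s1},\zeta_s)$ and conditions $w_s\in\bP(Z)$ such that
\begin{enumerate}
\item[(a)] $t_{s0}$ and $t_{s1}$ are lower bounds of the chain $E_s=\{t^*\}\cup\{t_{s\restr(\eta+1)}:\eta\in\dom(s)\}$;
\item[(b)] the $w_s$ decrease and lie below $t^*$, and $e^*\cup w_s\leq r_s$.
\end{enumerate}

At stage $s$, let $w\in\bP(Z)$ be below $t^*$ and all earlier $w_{s'}$, and let $e$ be the base of $e^*\cup w$. By (b), $e^*\cup w$ is a lower bound of $E_s$. So Lemma \ref{bounds}(2) gives a lower bound $t\in\bT$ of $E_s$ with $e\cup t\equiv e^*\cup w$. By Claim \ref{root}, choose a fork $(r_s,t_{s0},t_{s1},\zeta_s)$ below $t$ whose base $e'$ satisfies
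$$e'\restr(\theta_n\cup\dom(e))\subseteq e^*.$$
Then $r_s\cup e$ is a condition, and its part outside $Z$ is exactly $e^*$. Moreover $r_s\cup e\leq e\cup t\leq w$. By Lemma \ref{bounds}(2) there is $w_s\leq w$ in $\bP(Z)$ with $e^*\cup w_s\equiv r_s\cup e$. This completes stage $s$.

Finally, let $w\in\bP(Z)$ be below all $w_s$, and let $G$ be generic over $V'$ containing $r^*=e^*\cup w$. For a branch $x\in W$ of $\Sigma$, the chain $\{t_{x\restr(\eta+1)}:\eta<\theta\}$ lies in $W$, and $r^*\restr[\kappa,\Theta)\in G$ is a $\leq_\kappa$-lower bound of it. By Lemma \ref{bounds}(2), applied in $W$, it has a lower bound $t_x\in\bS$.

The set $X=\{\zeta_s:s\in\Sigma\}$ has size $<\kappa$. Extend $t_x$ in $\bS$ to force $\dot b\restr X=f_x$, where $f_x\in\lev_X$. If $x$ and $x'$ split at $s$, then $f_x(\zeta_s)\neq f_{x'}(\zeta_s)$. By Lemma \ref{many}, $|\lev_X|\geq\kappa$ in $V[G]$, a contradiction.
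\end{proof}

\section{The Main Theorem}\label{maintheorem}

\begin{theorem}\label{main}
Let $\delta\leq\delta^*$ have cofinality $\omega$, and let $G$ be generic for the forcing $\bP$ of Definition \ref{P}. In $V[G]$, the cardinal $\aleph_\delta$ is a strong limit, and every regular cardinal in $[\aleph_2,\aleph_{\delta+1}]$ has the super tree property. If $\delta=\delta^*$, then $\aleph_\delta$ is the first fixed point of the aleph function.
\end{theorem}

The theorem follows from three statements about $V[G]$:
\begin{enumerate}
\item $\kappa_\xi=\aleph_\xi$ for all $\xi\leq\delta+1$, and $\Theta$ is a strong limit;
\item every $\kappa\in K$ above $\kappa_1$ has the super tree property;
\item $\kappa_\xi^+$ has the super tree property for every limit $\xi\leq\delta$.
\end{enumerate}

\section*{Proof of (1)}

Each $\kappa\in K$ stays regular by Lemma \ref{cc}, so the limits of $K$ remain cardinals. Let $\nu\leq\Theta$ be such a limit; it is singular in $V$. If $(\nu^+)^V$ were not regular in $V[G]$, its cofinality would be less than some $\kappa\in K\cap\nu$. By Lemma \ref{cc} a witness would lie in a $\kappa$-c.c.\ extension of $V$, which is impossible.

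For $\kappa\in K$, the Laver property gives unboundedly many main coordinates $\gamma<\kappa$ with $\ell(\gamma)=\emptyset$. So all cardinals in $(\kappa^-,\kappa)$ are collapsed. Finally, $\Theta$ is a strong limit by \eqref{short}.

\section*{Proof of (2)}

Let $\kappa\in K$ and $\theta_n<\kappa\leq\theta_{n+1}$, with $n\geq1$. We keep the notation $\theta,W,A,\bS,T$ of \S\ref{factoring}. We first construct generic embeddings, which will also serve for (3).

Given $\chi\geq|V_{\Theta+\omega}|$, choose $j:V\to N$ with critical point $\kappa$ such that $j(\kappa)>\chi$, ${}^\chi N\subseteq N$, and $j(\ell)(\kappa)$ is a $\bP_\kappa$-name for $\bT^\kappa$. In $j(\bP)$, the ordinal $\kappa$ is a main coordinate of the block $[\kappa^-,j(\kappa))$. So $j(\bP)_{\kappa+1}$ is equivalent to $\bP_\kappa*\dot\bT^\kappa$, and $G_\kappa*T$ is generic for it.

In $N[G_\kappa][T]$, let $\bA^*$ and $\bT^*$ be the posets $\bA^{\kappa+1}$ and $\bT^{\kappa+1}$ of $j(\bP)$. That model is closed under $\chi$-sequences in $W[T]$, so $\bT^*$ is $\kappa^-$-closed in $W[T]$. Since $j$ fixes $\theta_{n-1}$ and $\theta_n$, we have
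$$\bA^*=\bC_{n-1}(X)\times\bC_n(X')$$
for some $X,X'$. By the closure of $N$, this is a Cohen product below $\kappa$ in the sense of $V$. The embedding $j$ maps $\bA^\kappa$ isomorphically onto the part of $\bA^*$ with coordinates in $j[\Theta]$. Let $\bA'$ be the remaining part, so that $\bA^*\cong\bA^\kappa\times\bA'$.

The set $j[T]$ lies in $N[G_\kappa][T]$, is $\leq_{\kappa+1}$-directed, and has size at most $\chi$. The coordinates of its members have memory and degree at least $j(\kappa)$. By Lemma \ref{bounds} in $N$, it has a lower bound $u^*\in\bT^*$. In $V[G]$, put
$$\bR=\bS*\bigl(\bA'\times\{u\in\dot\bT^*:u\leq\dot u^*\}\bigr).$$
An extension of $V[G]$ by $\bR$ has the form $W[T][A^*\times T^*]$, with $j[A]\subseteq A^*$ and $j[T]\subseteq T^*$.

\begin{claim}\label{lift}
$\bR$ adds a $(\kappa,\chi)$-embedding of $V[G]$.
\end{claim}

\begin{proof}
By Corollary \ref{projection} in $N$, the filters $G_\kappa*T$ and $A^*\times T^*$ generate a $j(\bP)$-generic filter $H$ over $N$. Each member of $G$ is extended by some $p\cup a\cup t$ with $p\in G_\kappa$, $a\in A$ and $t\in T$. Its image $p\cup j(a)\cup j(t)$ is in $H$. So $j$ lifts to $j:V[G]\to N[H]$.
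\end{proof}

By Easton's lemma over $W$, the cardinal $\kappa$ is regular in $W[T][A^*]$, and
\begin{equation}\label{cover}
(W,W[T][A^*])\text{ has the $\kappa$-covering property},
\end{equation}
that is, sets of ordinals of size $<\kappa$ in the larger model are covered by such sets from $W$.

\begin{claim}\label{split}
Let $\sigma\in K$ and $\theta_n\leq\sigma<\kappa$. Then $\bA^*$ factors as $\bA_0\times\bA_1$ so that, in $W[T][A_1]$, the forcing $\bA_0$ is $\sigma$-c.c.\ and $\bT^*$ is $\sigma$-closed.
\end{claim}

\begin{proof}
Let $\bA_1$ be $\bC_n(X')$ if $\sigma=\theta_n$, and trivial otherwise. Then $\bA_1$ is $\sigma$-closed in $V[G_\sigma]$, and the other factor $\bA_0$ is a Cohen product below $\sigma$. By Lemma \ref{cc}, $\bA_0$ is $\sigma$-c.c.\ in $W[A_1]$, and the ${<}\sigma$-sequences of that model lie in $W$. By Easton's lemma, $T$ adds no ${<}\kappa$-sequences to $W[A_1]$, so both facts persist in $W[T][A_1]$. Since $\bT^*$ is $\sigma$-closed in $W[T]$, it remains so.
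\end{proof}

Now let $D\in V[G]$ be a level sequence of a $(\kappa,\lambda)$-tree $F$. Take $\chi$ at least the size of $[\lambda]^{<\kappa}$ in $V[G]$, and force with $\bR$. Define
$$b(\alpha)=j(D)(j[\lambda])(j(\alpha))\qquad(\alpha<\lambda).$$
For $Y\in([\lambda]^{<\kappa})^{V[G]}$ we have $j(Y)=j[Y]$ and $j(\lev_Y)=j[\lev_Y]$. Hence $b\restr Y\in\lev_Y$, and $b$ is a cofinal branch of $F$.

We bring $b$ back to $V[G]$ in three steps.
\begin{itemize}
\item Apply Lemma \ref{formerly} over the model $W[T][A_1]$ given by Claim \ref{split} for $\sigma=\theta_n$. There $2^\theta\geq\kappa$ by Lemma \ref{many}, and the levels of $F$ are indexed by a cofinal set by \eqref{cover}. So $b\in W[T][A^*]$.
\item The Cohen product $\bA^\kappa\times\bA'\times\bA'$ is $\kappa$-c.c.\ in $W[T]$, so $\bA'\times\bA'$ is $\kappa$-c.c.\ in $W[T][A]$. By \eqref{cover} and Lemma \ref{square}, $b\in W[T][A]=V[G][T]$.
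\item By Theorem \ref{Sbranch}, $b\in V[G]$.
\end{itemize}
Now $j(b)\restr j[\lambda]=j(D)(j[\lambda])$, and $j[\lambda]=\bigcup j[C]\in j(C)$ for every club $C\subseteq[\lambda]^{<\kappa}$ of $V[G]$. By elementarity, every such club contains some $Y$ with $b\restr Y=D(Y)$. So $b$ is ineffable for $D$.

\section*{Proof of (3)}

Let $\nu=\kappa_\xi$, with $\xi\leq\delta$ a limit, and let $\tau$ be its cofinality in $V[G]$. We check the hypotheses of Theorem \ref{singular} in $V[G]$.

If $\xi<\delta$, then $\epsilon_n<\xi<\epsilon_{n+1}$ for some $n\geq3$, and $\tau\leq\xi<\theta_{n-2}$ by Lemma \ref{theta}. By \eqref{short}, all ${<}\tau$-sequences lie in $V[G_{\theta_{n-1}}]$, where $\nu$ is a strong limit of cofinality $\tau$. So $\nu^{<\tau}=\nu$. If $\xi=\delta$, then $\tau=\omega$ and this equality is trivial.

In either case, given $\rho<\nu$, we can find $n\geq3$ and $\sigma,\kappa\in K\cap(\rho,\nu)$ with
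$$\tau<\theta_{n-2}\qquad\text{and}\qquad\theta_n\leq\sigma<\kappa\leq\theta_{n+1}.$$
For any large $\chi$, let $\bR$ be the forcing built in the proof of (2) for $\kappa$ and $\chi$. It adds a $(\kappa,\chi)$-embedding by Claim \ref{lift}.

The forcing $\bS$ is $\tau^+$-closed by Lemma \ref{Sclosed}. So by \eqref{short}, all $\tau$-sequences of $V[G][T]$ lie in $V[G_{\theta_{n-1}}]$. The two factors of $\bA'$, and $\bT^*$, are $\tau^+$-closed in $V[G_{\theta_{n-1}}]$, $V[G_{\theta_n}]$ and $W[T]$ respectively. Hence they are $\tau^+$-closed in $V[G][T]$, and $\bR$ is $\tau^+$-closed in $V[G]$.

By Claim \ref{split} and Easton's lemma, every $\rho$-sequence of the extension by $\bR$ lies in $W[T][A^*]$. By \eqref{cover}, its range is covered by a set in $W$ of size $<\kappa$. So Theorem \ref{singular} applies. This proves (3), and with it Theorem \ref{main}. \qed

\section{An Obstruction in ZFC}\label{zfc}

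We now show that for $\delta<\delta^*$ the interval in Theorem \ref{main} cannot be made longer while $\aleph_\delta$ is a strong limit. The final count is the one in Solovay's theorem \cite{Solovay}. The point is to carry it out with a tree whose levels are small. For this we use the known fact that suitably closed sets are determined by their suprema below successor cardinals (compare \cite{Baum,Shelah}).

\begin{theorem}\label{sch}
Let $\nu=\aleph_\delta$ be a singular strong limit, and let $\theta<\nu$ be an infinite cardinal with $\theta^{|\delta|}=\theta$. If every $(\theta^+,\nu^+)$-tree has a cofinal branch, then $2^\nu=\nu^+$.
\end{theorem}

\begin{proof}
Fix bijections $e_\gamma:|\gamma|\to\gamma$ for $\gamma<\nu^+$. Call $P\subseteq\nu^+$ \emph{closed} if $\theta\subseteq P$, $P$ is closed under ordinal successors and countable suprema, and $e_\gamma[P\cap|\gamma|]=P\cap\gamma$ for all $\gamma\in P$. The intersection of two closed sets is closed. Every subset of $\nu^+$ of size $\rho\geq\theta$ lies in a closed set of size at most $\rho^{\aleph_0}$.

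\begin{claim}\label{count}
A closed set of size $\theta$ has at most $\theta$ closed subsets.
\end{claim}

\begin{proof}
For closed $P$, put $s_P(\sigma)=\sup(P\cap\sigma^+)$ for each cardinal $\sigma\in[\theta,\nu]$. As $P$ ranges over the closed subsets of a set of size $\theta$, there are at most $\theta^{|\delta|}=\theta$ such functions. So it suffices to show that $s_P=s_{P'}$ implies $P=P'$.

We prove $P\cap\sigma=P'\cap\sigma$ by induction on the cardinals $\sigma\in[\theta,\nu^+]$. The first case and the limit cases are clear. Suppose the equality holds for $\sigma$. The sets $P\cap\sigma^+$ and $P'\cap\sigma^+$ have no maximum, have the same supremum, and are closed under countable suprema. So their intersection is cofinal in both. For $\gamma$ in this intersection,
$$P\cap\gamma=e_\gamma[P\cap|\gamma|]=e_\gamma[P'\cap|\gamma|]=P'\cap\gamma.$$
Hence the equality holds for $\sigma^+$.
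\end{proof}

Let $\tau=\cf(\nu)\leq|\delta|$. For each $\beta<\nu^+$, choose closed sets $P_{\beta,k}$, $k<\tau$, of size $<\nu$ whose union includes $\beta$. Let $d_\beta$ be the characteristic function of $\{(k,\alpha):\alpha\in P_{\beta,k}\}$. Identifying $\tau\times\nu^+$ with $\nu^+$, put
$$F=\{d_\beta\restr X:\beta<\nu^+,\ X\subseteq\tau\times\beta,\ |X|\leq\theta\}.$$
Each $X$ of size at most $\theta$ lies in $\tau\times Y$ for some closed $Y$ of size $\theta$. Then $d_\beta\restr X$ is determined by $\langle P_{\beta,k}\cap Y:k<\tau\rangle$. By Claim \ref{count}, $|\lev_X|\leq\theta^\tau=\theta$. So $F$ is a $(\theta^+,\nu^+)$-tree.

Let $b$ be a cofinal branch, and put $B_k=\{\alpha:b(k,\alpha)=1\}$. Looking at $X=\tau\times\{\alpha\}$, we see that each $\alpha<\nu^+$ lies in some $B_k$. Fix $k$ with $|B_k|=\nu^+$. Looking at $X=\{k\}\times x$, we see that each $x\in[B_k]^\tau$ is included in some $P_{\beta,k}$. Each $P_{\beta,k}$ has fewer than $\nu$ subsets, so
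$$2^\nu=\nu^\tau\leq|[B_k]^\tau|\leq\nu^+.\qedhere$$
\end{proof}

\begin{coroll}\label{obstruction}
Let $\nu$ be a singular strong limit with $\nu<\aleph_\nu$. If all sufficiently large regular cardinals below $\nu$ have the strong tree property, then $2^\nu=\nu^+$ and there is a $\nu^{++}$-Aronszajn tree.
\end{coroll}

\begin{proof}
Write $\nu=\aleph_\delta$, so that $\delta<\nu$. Apply Theorem \ref{sch} with $\theta=2^\rho$, for a large enough $\rho\in[|\delta|,\nu)$. Then $(\nu^+)^\nu=\nu^+$, and Specker's theorem \cite{Specker} gives the tree.
\end{proof}

\section{Conclusion}

Below the first fixed point the two results match. An interval of the super tree property that starts at $\aleph_2$ can reach the successor of a strong limit of countable cofinality, and it can never reach the double successor.

We have not decided whether the super tree property can hold at all regular cardinals above $\aleph_1$. By Corollary \ref{obstruction}, in such a model every uncountable strong limit cardinal, beginning with $\beth_\omega$, would be a fixed point of the aleph function. A negative answer would follow if the hypothesis $\nu<\aleph_\nu$ could be removed from that corollary. Our forcing stops at the same place: the proof of (3) needs the memories of the Cohen coordinates to exceed the cofinalities of the singular cardinals already passed, and at a fixed point those cofinalities are unbounded.

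\end{document}
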